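\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\com{\mathbb{C}}
\newcommand\fp{\mathbb{F}_p}
\newcommand\pp{\mathbb{P}}
\newcommand\af{\mathbb{A}}
\newcommand\gm{\mathbb{G}_m}
\newcommand\lef{\mathbb{L}}
\newcommand\un{\mathbf{1}}
\newcommand\oo{\mathcal{O}}
\newcommand\cb{\mathcal{B}}
\newcommand\cc{\mathcal{C}}
\newcommand\cp{\mathcal{P}}
\newcommand\cs{\mathcal{S}}
\newcommand\ct{\mathcal{T}}
\newcommand\cx{\mathcal{X}}
\newcommand\cy{\mathcal{Y}}
\newcommand\cz{\mathcal{Z}}
\newcommand\sg{\mathfrak{S}}
\newcommand\hl{H_{\mathrm{lim}}}
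\DeclareMathOperator\chow{Chow}
\DeclareMathOperator\ch{CH}
\DeclareMathOperator\num{Num}
\DeclareMathOperator\homm{Hom}
\DeclareMathOperator\spe{Spec}
\DeclareMathOperator\res{Res}
\DeclareMathOperator\ke{Ker}
\DeclareMathOperator\cok{Coker}

\begin{document}
\title{On acyclic Chow motives and the failure of motivic Hurewicz-type theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that singular cohomology does not detect integral Chow motives. For every prime $p$ there is a non-zero $p$-primary torsion Chow motive over $\com$, defined over $\q$, whose integral singular cohomology vanishes. The same holds for \'etale cohomology over every field of characteristic $\neq p$ that is not algebraic over a finite field.

The main tool is {\it limit cohomology}. It is obtained by taking motivic nearby cycles, then the weight complex, and then cycles modulo numerical equivalence with $\fp$-coefficients. This functor is multiplicative and can be strictly larger than \'etale cohomology; Young symmetrizers turn the difference into an acyclic motive. Limit cohomology also shows that extension of scalars on Chow motives is not conservative for {\it any} non-trivial extension of number fields.
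\end{abstract}

\noindent\textbf{\textit{Mathematics Subject Classification.}} Primary 14C15; Secondary 14C25, 14F42, 18G80.

\noindent\textbf{\textit{Key words and phrases.}} Chow motives, weight complex, pure functors, conservativity, Hurewicz theorems, nearby cycles, Rost nilpotence.

\tableofcontents

\section*{Introduction}

By the stable Hurewicz theorem, singular homology detects bounded below spectra. Bondarko explained this in terms of weight structures and removed the boundedness assumption: the spectra with zero homology are exactly the weight-degenerate ones \cite[\S4.2]{bkw}. He also proved that a weight-exact functor is conservative up to weight-degenerate objects if, on the hearts, it is full and kills only nilpotent endomorphisms \cite[Proposition 3.2.1]{bkw}. Much of the interest in such statements comes from geometric motives. Their Chow weight structure is bounded, and so the weight complex functor detects them. Thus the motivic Hurewicz problem starts with a question on the heart: {\it is a Chow motive with zero singular cohomology necessarily zero?}

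For rational coefficients this is the pure case of the conservativity conjecture \cite{ayconj}. For integral coefficients the corresponding statement on mixed motives is known to fail, since the Bott element $\z/p\to \z/p(1)$ has an acyclic cone. However, this cone is not pure, and one detects it by applying cohomology to the terms of its weight complex. Pure torsion motives were found by Gorchinskiy and Orlov \cite{go} and studied by Vishik \cite{vtors}. Their examples come from torsion in the cohomology of surfaces, and are not acyclic.

In this paper we answer the integral question negatively. For every prime $p$ we construct a Chow motive $N$ over $\q$, killed by a power of $p$, such that
$$N_{\com}\neq 0\quad\text{and}\quad H^*_{sing}(N_{\com},\z)=0;$$
see Theorem \ref{tmain}, which also treats positive characteristic. So an acyclic motive can lie in the heart of the Chow weight structure, and a homologically trivial correspondence on a complex variety can be a non-zero idempotent. All tensor powers of $N$ are non-zero. Moreover, acyclic Chow motives generate an infinite ascending chain of tensor ideals (Corollary \ref{cmain}). Our motives are torsion, and so the conjecture with rational coefficients is not affected.

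The difficulty is to prove that a motive without cohomology is non-zero. For this we let a variety degenerate, take the weight complex of its nearby cycles, and apply the functor of cycles modulo numerical equivalence with $\fp$-coefficients. This is a pure functor, in the sense of \cite[\S2.4]{bkw}, applied to the limit motive. We call the result {\it limit cohomology}. We find a surface whose limit cohomology has dimension at least $16p$, whereas its \'etale cohomology with $\fp$-coefficients has dimension at most $16p-8$. A suitable idempotent, acting on a large power of this surface, then kills the second theory but not the first one.

These idempotents are due to J. Smith \cite[Appendix C]{rav}. The idea of using them to pass between vanishing theorems and inequalities of dimensions is taken from the work of Kuhn and Lloyd \cite{kl} in chromatic homotopy theory. The search for our surface was suggested by the examples in \cite[\S2]{bms}, where the de Rham cohomology of a reduction modulo $p$ is larger than \'etale cohomology.

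Limit cohomology applies to extension of scalars as well. The Rost nilpotence principle predicts that this functor kills only nilpotent endomorphisms of Chow motives; it is stated as a conjecture in \cite{diaz}. It is known for projective homogeneous varieties \cite{cgm}, for surfaces and birationally ruled threefolds in characteristic zero \cite{gille,rs}, and for twisted Milnor hypersurfaces \cite{dmz}. We prove that for every extension of number fields $L\neq F$ some non-zero Chow motive over $F$ vanishes over $L$ (Theorem \ref{tbc}).

The paper is organized as follows. In \S\ref{srem} we collect the facts on motives that we need and define a numerical pure functor. In \S\ref{slim} we construct limit cohomology and estimate it for certain algebraic mapping tori. Acyclic motives are constructed in \S\ref{sacyc}. Extension of scalars is studied in \S\ref{sbc}.

\section{Motives and weight complexes: reminder}\label{srem}

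We fix notation in \S\ref{snot} and list the quoted results on motivic categories in \S\ref{sdm}. In \S\ref{snum} we introduce the pure functor that is used throughout the paper.

\subsection{Some notation}\label{snot}

\begin{itemize}
\item We fix a prime $p$, invertible on all our schemes, and put $R=\z_{(p)}$.

\item $\chow(F,\Lambda)$ is the category of contravariant Chow motives over a field $F$ with coefficients in $\Lambda$. We write $h(Y)$ for the motive of a smooth projective equidimensional $F$-scheme $Y$, and $h(\pp^1)=\un\oplus\lef$. A {\it twist} of $M$ is an object $M\otimes \lef^q$, $q\in\z$.

\item $H^*(N,\Lambda)$ is the \'etale cohomology of $N$ over a separable closure of $F$. We call $N\in\chow(F,\z)$ {\it acyclic} if $H^*(N,\z/q)=0$ for all primes $q\neq\operatorname{char}F$. For $F=\com$ this means that the integral singular cohomology of $N$ is zero.

\item A {\it super} module is a $\z/2$-graded one. The symmetric group $\sg_n$ acts on its $n$th tensor power with Koszul signs.

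\item $\Gamma$ is a cyclic group of order $p$ with generator $\gamma$. For a finite-dimensional representation $V$ of $\Gamma$ the spaces $V^\Gamma$, $V_\Gamma$ and $(V^*)^\Gamma$ have the same dimension.
\end{itemize}

\begin{rema}\label{rstand}
We will use three standard operations.

1. The $p$-primary torsion of a Chow group maps isomorphically onto the torsion of its localization at $p$. Hence an object of $\chow(F,R)$ with torsion identity comes from an integral motive killed by a power of $p$.

2. Let $F'/F$ be finite and separable, and let $N=(Y,\varepsilon)$ be a motive over $F'$. Since $Y\times_{F'}Y$ is open and closed in $Y\times_FY$, the same pair defines a motive $\res N$ over $F$, which is zero only if $N$ is. If $L/F$ is a field extension and $F'\otimes_FL=\prod L_i$, then $(\res N)_L=\bigoplus\res (N_{L_i})$.

3. If we embed $Y$ into a large projective space and blow it up, then $h(Y)\otimes \lef$ becomes a summand of the motive of the blow-up. So, up to a twist, all our examples can be found in rational varieties.
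\end{rema}

\subsection{Motivic categories: basics}\label{sdm}

For a quasi-compact separated scheme $T$ let $D(T)$ be the homotopy category of modules over Spitzweck's motivic cohomology spectrum with $\fp$-coefficients \cite{spi}. We write $\un$ for its unit and $\lef=\un(-1)[-2]$.

\begin{pr}\label{pdm}
\begin{enumerate}
\item\label{isix} The categories $D(T)$ are symmetric monoidal. The functors $f^*$ and $f_*$ satisfy smooth base change, and also base change and the projection formula for proper $f$. They satisfy localization, and hence nil-invariance and the Mayer--Vietoris property for open and for closed coverings. They are continuous for cofiltered limits of schemes with affine transition maps.

\item\label{ipur} Let $A$ be a discrete valuation ring with fraction field $F$, closed point $i$ and generic point $j$. Then the cone of $\un\to j_*\un$ is $i_*\un(-1)[-1]$, and $\homm_{D(A)}(\un,\un(1)[2])=0$. Also, $\homm_{D(F)}(\un,\un(1)[1])=F^\times/p$ naturally in $F$, and the classes of units of $A$ come from $D(A)$.

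\item\label{ichow} For a field $F$ there is a symmetric monoidal functor $\chow(F,\fp)\to D(F)$ that sends $h(Y)$ to $(Y\to\spe F)_*\un$.

\item\label{iwc} For a perfect field $k$ this functor identifies $\chow(k,\fp)$ with the heart of a bounded weight structure on the category $D^c(k)$ of compact objects; these are exactly the dualizable objects. The weight complex functor
$$t:D^c(k)\to K^b(\chow(k,\fp))$$
is exact and symmetric monoidal, and is the obvious embedding on the heart.
\end{enumerate}
\end{pr}
\begin{proof}
For assertion \ref{isix} see \cite{aysix,cdbook,spi}, and \cite[Appendix C]{hoy} for non-noetherian schemes. Assertion \ref{ipur} combines purity with the computation of motivic cohomology in weight one; see \cite[\S7]{spi} in mixed characteristic and \cite{cdint}, \cite[Appendix C]{dfjk} in equal characteristic. Assertion \ref{ichow} follows from the comparison of $D(F)$ with Voevodsky motives \cite{cdint}. For assertion \ref{iwc} see \cite{bws,bzp}, \cite[Corollary 3.5]{sos} and \cite[Corollary 4.5]{aoki}.
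\end{proof}

\subsection{A numerical pure functor}\label{snum}

Let $k$ be perfect. For $P\in \chow(k,\fp)$ let $\num^q(P)$ be the quotient of $\homm(\lef^q,P)$ by the kernel of its composition pairing with $\homm(P,\lef^q)$. Thus $\num^q(Y)=\num^q(h(Y))$ is the quotient of $\ch^q(Y)$ by the cycles all of whose intersection numbers, computed over $k$, are divisible by $p$. The space $\num^q(P)$ is a subquotient of $H^{2q}(P,\fp)$; in particular, it is finite-dimensional.

For $M\in D^c(k)$ we put
$$\Theta^{i,q}(M)=H^i(\num^q(t(M))),\qquad \Theta(M)=\bigoplus_{i,q}\Theta^{i,q}(M).$$
We regard $\Theta(M)$ as a super space using the parity of $i$. The functor $\Theta$ converts distinguished triangles into long exact sequences, and on Chow motives it is concentrated in degree $i=0$. It is a numerical version of the Chow-weight homology of \cite{bsos}.

\begin{lem}\label{ltheta}
1. $\Theta^{i,q}(M^\vee)$ is naturally dual to $\Theta^{-i,-q}(M)$.

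2. $\Theta$ is lax symmetric monoidal, and the maps $\Theta(M)\otimes\Theta(M')\to\Theta(M\otimes M')$ are injective. They are bijective if $M'$ is {\it mixed Tate}, that is, lies in the triangulated subcategory generated by the $\lef^q$.
\end{lem}
\begin{proof}
1. By definition $\num^q(P^\vee)$ is dual to $\num^{-q}(P)$, and $t$ respects duals.

2. Consider the product $\num(P)\otimes\num(P')\to\num(P\otimes P')$. We have $\langle x\otimes x',y\otimes y'\rangle=\langle x,y\rangle\langle x',y'\rangle$. Hence the transpose of the product for $P^\vee$ and $P'^\vee$ is a natural retraction of this map. So the complex $\num(t(M))\otimes \num(t(M'))$ is a direct summand of $\num(t(M\otimes M'))$. If $M'$ is mixed Tate, then $t(M')$ is isomorphic to a complex of sums of twists of $\un$, and for such a complex the product is bijective termwise.
\end{proof}

\section{On limit cohomology}\label{slim}

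In \S\ref{snear} we prove a K\"unneth formula for nearby cycles. In \S\ref{sdeflim} we define limit cohomology and compute a part of it. In \S\ref{stori} we bound it from below for mapping tori.

\subsection{Nearby cycles over infinitely ramified fields}\label{snear}

Let $\oo_0$ be a henselian discrete valuation ring with uniformizer $\pi$, fraction field $K_0$, and finite residue field $k_0$. Let $K$ be either a separable closure of $K_0$, or the field $K_0(\pi^{1/p^\infty})$ generated by a compatible system of roots of $\pi$. Denote its valuation ring by $\oo$ and its residue field by $k$. So $k=\overline{k_0}$ in the first case and $k=k_0$ in the second one.

All $\oo_0$-schemes below are separated and of finite type. For such a scheme $\cy$ consider $j:\cy_K\to\cy_\oo$ and $i:\cy_k\to\cy_\oo$, and put
$$\Psi_\cy=i^*j_*:D(\cy_K)\to D(\cy_k),\qquad \psi_\cy=\Psi_\cy(\un).$$
For $\cy=\spe\oo_0$ we just write $\Psi$. These functors are lax symmetric monoidal. They commute with twists, smooth pull-backs and proper push-forwards.

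\begin{lem}\label{lunit}
The unit map $\un\to\Psi(\un)$ is an isomorphism.
\end{lem}
\begin{proof}
The ring $\oo$ is the union of the discrete valuation rings $\oo_\alpha$ of the finite subextensions $K_\alpha/K_0$. Let $Q_\alpha$ be the cone of $\un\to j_{\alpha*}\un$ in $D(\oo_\alpha)$. By continuity, the cone of $\un\to j_*\un$ is the colimit of the pull-backs of the $Q_\alpha$. So it suffices to show that the transition map $g^*Q_\alpha\to Q_\beta$ is zero if $p$ divides the ramification index of $g:\spe\oo_\beta\to\spe\oo_\alpha$.

We use Proposition \ref{pdm}(\ref{ipur}). Both objects are isomorphic to $i_{\beta*}\un(-1)[-1]$, whose endomorphism ring is $\fp$. Hence it is enough to check that the map of one-dimensional spaces
$$\homm(\un,Q_\alpha(1)[1])\to\homm(\un,Q_\beta(1)[1])$$
vanishes. This is the map $K_\alpha^\times/\oo_\alpha^\times K_\alpha^{\times p}\to K_\beta^\times/\oo_\beta^\times K_\beta^{\times p}$, which is multiplication by the ramification index.
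\end{proof}

\begin{defi}\label{dmodels}
1. A {\it nodal curve} is a regular flat projective curve $\cb$ over $\oo_0$ whose generic fibre is smooth and whose special fibre is a reduced divisor with strict normal crossings. We also require that the components of the special fibre are geometrically connected and that its nodes are rational.

2. A projective $\oo_0$-scheme $\cy$ with a morphism to a nodal curve $\cb$ is {\it elementary} if this morphism is smooth over a neighbourhood of the nodes, and $\cy$ is smooth over $\oo_0$ outside the fibres over the nodes. We write $Y_v$ and $Y_\nu$ for the preimages in $\cy_k$ of a component $v$ and of a node $\nu$. They are smooth and projective over $k$.

3. An $\oo_0$-scheme $\cy$ has the {\it K\"unneth property} if the map
$$\Psi_\ct(M)\boxtimes\psi_\cy\to\Psi_{\ct\times\cy}(M\boxtimes\un)$$
is invertible for every $\oo_0$-scheme $\ct$ and every $M\in D(\ct_K)$.
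\end{defi}

\begin{pr}\label{pkun}
\begin{enumerate}
\item\label{ik1} A smooth $\oo_0$-scheme $\cy$ has the K\"unneth property, and $\psi_\cy=\un$.

\item\label{ik2} An elementary scheme $\cy$ has the K\"unneth property, and the cone of $\un\to\psi_\cy$ is $\bigoplus_\nu (Y_\nu\to\cy_k)_*\lef[1]$.

\item\label{ik3} The K\"unneth property is preserved by products. It descends along \'etale maps $\cy'\to\cy$ that have sections Zariski locally on $\cy_k$.

\item\label{ik4} Let $\cy$ be projective with smooth generic fibre $Y$, and assume that it has the K\"unneth property. Then $\Psi(M)\otimes\Psi(h(Y_K))\to\Psi(M\otimes h(Y_K))$ is invertible for all $M\in D(K)$.
\end{enumerate}
\end{pr}
\begin{proof}
\ref{ik1}. Combine Lemma \ref{lunit} with smooth base change.

\ref{ik2}. We use Deligne's method of passing from a global statement to a local one \cite{del}. Near a node, a nodal curve is \'etale over $\spe\oo_0[x,y]/(xy-\pi)$. This scheme is open in the blow-up $\cb$ of $\pp^1_{\oo_0}$ at the origin of the special fibre. So by smooth base change it suffices to treat $\cy=\cb$.

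By assertion \ref{ik1}, the cone of the K\"unneth map is supported on $\ct_k\times\{\nu\}$, where $\nu$ is the node. Hence it vanishes if its push-forward to $\ct_k$ does. After this push-forward the map becomes
$$\Psi_\ct(M)\boxtimes\Psi(h(\pp^1))\to\Psi_\ct(M\boxtimes h(\pp^1)).$$
It is invertible by Lemma \ref{lunit}, since $h(\pp^1)=\un\oplus\lef$.

The cone of $\un\to\psi_\cb$ is supported at $\nu$ as well, and so it can be computed after pushing forward to $\spe k$. The blow-down gives maps
$$h(\pp^1_k)\to(\cb_k\to\spe k)_*\un\to\Psi(h(\pp^1_K)).$$
Their composition is invertible by assertion \ref{ik1}, and the first map has cone $\lef$. Thus the second one has cone $\lef[1]$.

\ref{ik3}. For a product, apply the property to one factor at a time. For descent, note that pull-back along $\ct_k\times\cy'_k\to\ct_k\times\cy_k$ is conservative and respects the K\"unneth map.

\ref{ik4}. Take $\ct=\spe\oo_0$ and push forward to $\spe k$.
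\end{proof}

\begin{rema}
Motivic nearby cycles were introduced by Ayoub \cite{aysix}. Our coefficients are killed by $p$, and this is why the naive functor $i^*j_*$ over $\oo$ suffices. Infinitely ramified rings are used in a similar way by Annala and Elmanto \cite{ae}.
\end{rema}

\subsection{Limit cohomology: definition and basic properties}\label{sdeflim}

We call a smooth projective $K_0$-scheme {\it admissible} if it has a projective model with the K\"unneth property. An object of $\chow(K_0,R)$ is {\it admissible} if it is a summand of a finite sum of twists of motives of admissible schemes. For such a motive $P$ we write $\Psi(P)$ for the value of $\Psi$ on the image of $P$ in $D(K)$.

By Proposition \ref{pkun}, admissible motives form a rigid tensor category on which $\Psi$ is symmetric monoidal. Hence $\Psi(P)$ is dualizable.

\begin{defi}
The {\it limit cohomology} of an admissible motive $P$ is the bigraded space $\hl(P)=\Theta(\Psi(P))$. We write $\hl(Y)$ for $\hl(h(Y))$.
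\end{defi}

\begin{pr}\label{plim}
\begin{enumerate}
\item\label{il1} If $\hl(P)\neq0$, then $P_K$ is non-zero in $\chow(K,\fp)$.

\item\label{il2} There are $\sg_n$-equivariant injections $\hl(P)^{\otimes n}\to\hl(P^{\otimes n})$.

\item\label{il3} If $Y$ is admissible of dimension $d$, then $\hl^{i,q}(Y)$ is dual to $\hl^{-i,d-q}(Y)$, compatibly with automorphisms of $Y$.

\item\label{il4} Let $Y$ have an elementary model $\cy\to\cb$. Order the components of $\cb_k$, and let
$$\partial^q:\bigoplus_v\num^q(Y_v)\to\bigoplus_\nu\num^q(Y_\nu)$$
be the difference of the restriction maps. Then $\hl^{1,q}(Y)=\cok\partial^q$ and $\hl^{0,0}(Y)=\ke\partial^0$. These identifications respect those automorphisms of $\cy\to\cb$ that preserve each $v$.
\end{enumerate}
\end{pr}
\begin{proof}
Assertion \ref{il1} is clear. Assertions \ref{il2} and \ref{il3} follow from Lemma \ref{ltheta} and the equality $h(Y)^\vee=h(Y)\otimes\lef^{-d}$.

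\ref{il4}. Put $A=(\cy_k\to\spe k)_*\un$. The closed covering by the $Y_v$ and Proposition \ref{pkun}(\ref{ik2}) give distinguished triangles
$$A\to\bigoplus_v h(Y_v)\to\bigoplus_\nu h(Y_\nu),\qquad A\to\Psi(h(Y))\to\bigoplus_\nu h(Y_\nu)\otimes\lef[1].$$
By the first one, $\Theta^{0,q}(A)=\ke\partial^q$ and $\Theta^{1,q}(A)=\cok\partial^q$. The last term of the second triangle has non-zero $\Theta^{i,q}$ only for $i=-1$ and $q\ge1$.
\end{proof}

\subsection{On mapping tori}\label{stori}

Let $S$ be the elliptic curve $y^2+xy=x^3+\pi^2$ over $K_0$. It has split reduction of type $I_2$. So its minimal regular model $\cs$ is a nodal curve whose special fibre consists of two projective lines meeting in two points. Let $U_1$ and $U_2$ be the complements of these two points in the special fibre. Then $U_1\cap U_2=U'\sqcup U''$, where $U'\cong U''\cong\gm$.

We glue the trivial $\Gamma$-torsors on $U_1$ and $U_2$ by $1$ over $U'$ and by $\gamma$ over $U''$. The total space is a cycle of $2p$ projective lines. Since $\oo_0$ is henselian and $\cs$ is proper, this torsor extends to a finite \'etale $\Gamma$-torsor $\cs'\to\cs$. The generic fibre $S'$ is geometrically connected of genus one. It has a rational point by Hensel's lemma, and so it is an elliptic curve.

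If $\Gamma$ acts on a smooth projective $K_0$-scheme $Y$, we define its {\it mapping torus} as $T(Y)=(Y\times S')/\Gamma$. It is smooth and projective over $S$.

\begin{pr}\label{ptorus}
Assume that the action of $\Gamma$ extends to an elementary model $\cy$ of $Y$. Then $T(Y)$ is admissible, and both the even and the odd part of $\hl(T(Y))$ have dimension at least $2\dim\hl(Y)^\Gamma$.
\end{pr}
\begin{proof}
The model $\cz=(\cy\times\cs')/\Gamma$ has the K\"unneth property by Proposition \ref{pkun}(\ref{ik2},\ref{ik3}).

For an open $U\subset\cs_k$ let $\Psi(\cs,U)$ be the push-forward of $\psi_\cs|_U$ to $\spe k$. Define $\Psi(\cz,U)$ in the same way, using the preimage of $U$ in $\cz_k$. For $U=U_1,U_2,U',U''$ the object $\Psi(\cs,U)$ is mixed Tate by Proposition \ref{pkun}(\ref{ik2}).

A trivialization of our torsor over $U$ lifts $U$ to an open subset $\tilde U$ of $\cs'_k$. The \'etale map $\cy\times\cs'\to\cz$ identifies $\cy_k\times\tilde U$ with the preimage of $U$. Since $\psi_{\cy\times\cs'}=\psi_\cy\boxtimes\psi_{\cs'}$, $\cy$ is proper and $\Psi(h(Y))$ is dualizable, we get
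$$\Psi(\cz,U)\cong\Psi(h(Y))\otimes\Psi(\cs,U).$$
The isomorphisms that come from $U_1$ and from $U_2$ agree over $U'$ and differ by $\gamma^{\pm1}\otimes1$ over $U''$.

Put $V=\hl(Y)$, $A=\Theta(\Psi(\cs,U_1)\oplus\Psi(\cs,U_2))$ and $B=\Theta(\Psi(\cs,U_1\cap U_2))$. Write the Mayer--Vietoris map $A\to B$ as $a+b$, where $b$ is its component from $U_2$ to $U''$. By Lemma \ref{ltheta}(2), the Mayer--Vietoris map for $\cz$ is
$$1\otimes a+\gamma^{\pm1}\otimes b:V\otimes A\to V\otimes B.$$
Its kernel contains $V^\Gamma\otimes\ke(a+b)$, and its cokernel surjects onto $V_\Gamma\otimes\cok(a+b)$. Comparing the two long exact sequences, we see that in each bidegree $\hl(T(Y))$ is at least as large as $V^\Gamma\otimes\hl(S)$.

Finally, $\hl(S)$ is non-zero in bidegrees $(0,0)$ and $(1,0)$ by Proposition \ref{plim}(\ref{il4}), and hence also in bidegrees $(0,1)$ and $(-1,1)$ by duality. So its even and odd parts have dimension at least $2$.
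\end{proof}

\section{On acyclic Chow motives}\label{sacyc}

In \S\ref{ssmith} we recall Smith's idempotents. In \S\ref{ssurf} we construct a surface whose limit cohomology is larger than its \'etale cohomology. The main theorem is deduced in \S\ref{smain}.

\subsection{Smith's idempotents}\label{ssmith}

The following lemma is a weak form of a result in \cite[Appendix C]{rav}.

\begin{lem}\label{lsmith}
For every $m\ge1$ there exist $n\ge1$ and an idempotent $e_m\in R[\sg_n]$ with the following properties.

1. $e_mV^{\otimes n}\ne0$ if $V$ is a super $\fp$-space whose even part has dimension at least $m$.

2. $e_mV^{\otimes n}=0$ if $V$ is a free super module over $R$ or $\fp$ of total rank less than $m$.
\end{lem}
\begin{proof}
Let $\lambda$ be the partition with parts $\lambda_i=(p-1)(m+1-i)$, $1\le i\le m$, and let $n=|\lambda|$. A box with leg length $l$ has arm length $(p-1)l+j$ for some $0\le j\le p-2$. So its hook length $pl+j+1$ is prime to $p$. We let $e_m$ be the Young symmetrizer of $\lambda$ divided by the product of the hook lengths.

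By the hook theorem \cite{br}, $e_m$ kills $(\q^{a|b})^{\otimes n}$ if and only if $\lambda_{a+1}>b$. The module $e_m(R^{a|b})^{\otimes n}$ is a direct summand of a free one. Hence the same criterion holds over $R$ and over $\fp$. Now $\lambda_{m+1}=0$, whereas $\lambda_{a+1}\ge m-a>b$ if $a+b<m$.
\end{proof}

\subsection{A surface with large limit cohomology}\label{ssurf}

Assume that $K_0$ contains a primitive $p$th root of unity $\zeta$.

For $r\ge2$ let $\cp_r$ be the closure of $\pp^1_{K_0}$ in $(\pp^1_{\oo_0})^r$ under the embedding given by $z_i=\pi^ix$, $1\le i\le r$. This is a nodal curve. Its special fibre is a chain of $r$ lines, and $z_v$ is a coordinate on the $v$th one. The $\nu$th node ($1\le\nu<r$) is the point
$$z_1=\dots=z_\nu=\infty,\qquad z_{\nu+1}=\dots=z_r=0;$$
the local equation there is $z_\nu^{-1}z_{\nu+1}=\pi$. The equations $z_i^p=1$ define $pr$ disjoint sections that avoid the nodes. We denote their union by $D$. Let $\gamma$ act on $\cp_r$ by $x\mapsto\zeta x$. It preserves all components and nodes, and permutes the sections in $D$ freely.

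For the rest of this subsection assume also that $-1$ is a $p$th power in $K_0$. Let $C$ be the smooth projective curve
$$y^p=f,\qquad f=\frac{(1-z_1^p)(1-z_3^p)}{(1-z_2^p)(1-z_4^p)},$$
with the action $\gamma(x,y)=(\zeta x,\zeta y)$.

\begin{pr}\label{psurf}
Let $Z$ be the surface $T(C)$.

1. $Z$ is admissible, and the even and the odd part of $\hl(Z)$ have dimension at least $8p$ each.

2. $\dim H^*(Z,\fp)\le16p-8$.
\end{pr}
\begin{proof}
1. Let $\cc$ be the normalization of $\cp_4$ in $C$. Locally on $\cp_4$ we have $f=g^pu^{\pm1}$, where $u$ is a unit or a local equation of $D$. Hence $\cc\to\cp_4$ is \'etale outside $D$. Over $D$ it is totally ramified, and $\cc$ is smooth over $\oo_0$ there.

At the nodes $\nu=1,2,3$ we can take $g=z_1$, $z_1/z_2$ and $z_1z_3/z_2$, respectively; then $u$ has the value $\pm1$. So the fibre over each node consists of $p$ rational points, which are distinguished by the value of $y/g$. Thus $\cc$ is a nodal curve. Its dual graph has four vertices in a row, with $p$ edges between any two consecutive ones.

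The function $y/g$ is $\gamma$-invariant for $\nu=1,3$, and is multiplied by $\zeta$ for $\nu=2$. So $\Gamma$ fixes the outer edges and permutes the middle ones freely. Proposition \ref{plim}(\ref{il4}), applied to $\cy=\cb=\cc$, gives
$$\hl^{0,0}(C)=\fp,\qquad \hl^{1,0}(C)\cong\fp^{p-1}\oplus(\fp[\Gamma]/\fp)\oplus\fp^{p-1},$$
with trivial action on the outer summands. The invariants in these two spaces have total dimension $2p$. By duality, $\dim\hl(C)^\Gamma\ge4p$. It remains to apply Proposition \ref{ptorus}.

2. The function $f$ is finite and non-zero at $x=0$ and $x=\infty$. Hence $\Gamma$ acts freely on $C$. The Euler characteristic of $C$ is $2p-4p(p-1)$, and so $\dim H^1(C/\Gamma,\fp)=4p-4$. The exact sequence
$$0\to H^1(\Gamma,\fp)\to H^1(C/\Gamma,\fp)\to H^1(C,\fp)^\Gamma\to H^2(\Gamma,\fp)$$
now gives $\dim H^*(C,\fp)^\Gamma\le4p-2$.

A representation $V$ of $\Gamma$ over $\fp$ defines a local system on $S$. Over a separable closure, its $H^0$ and $H^2$ have dimension $\dim V^\Gamma$, and its Euler characteristic is zero. So its total cohomology has dimension $4\dim V^\Gamma$. The Leray spectral sequence for $Z\to S$ finishes the proof.
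\end{proof}

\subsection{The main theorem}\label{smain}

\begin{theo}\label{tmain}
Let $p$ be any prime, and let $F$ be $\q$ or $\mathbb F_\ell(s)$, where $\ell\ne p$. There exists $N\in\chow(F,\z)$ with the following properties.
\begin{enumerate}
\item $N$ is acyclic, and its identity is killed by a power of $p$.
\item For every field $L\supset F$ and every $j\ge1$ the motive $N_L^{\otimes j}$ is non-zero, and it remains non-zero in $\chow(L,\fp)$.
\end{enumerate}
\end{theo}
\begin{proof}
Choose a finite place of $F$ with residue characteristic $\neq p$. Let $K_0$ be a finite separable extension of the henselization of $F$ at this place that contains $\zeta$ and a $p$th root of $-1$. We take for $K$ the separable closure of $K_0$; it is also a separable closure of $F$.

Let $Z$ be the surface of Proposition \ref{psurf}. Choose $b\ge1$ such that
$$m=(16p-8)^b+1\le(16p)^b/2.$$
Then $\dim H^*(Z^b,\fp)<m$. On the other hand, the even part of $\hl(Z^b)$ has dimension at least $m$ by Proposition \ref{plim}(\ref{il2}). Put
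$$N=e_m\,h(Z^b)^{\otimes n}\in\chow(K_0,R).$$

By Lemma \ref{lsmith}(1) and Proposition \ref{plim}(\ref{il2}) we have $\hl(N)\ne0$, and hence $\hl(N^{\otimes j})\neq0$ for all $j$. So $N_K^{\otimes j}$ is non-zero modulo $p$. This persists over every extension of $K$. Indeed, Chow groups modulo $p$ inject under purely inseparable extensions by the norm argument, and under extensions of an algebraically closed field by specialization.

By Lemma \ref{lsmith}(2) and the K\"unneth formula, $H^*(N,\fp)=0$. The group $H^*(N,\z_p)$ is finitely generated over $\z_p$, and its reduction embeds into $H^*(N,\fp)$. Thus it vanishes, and so does $H^*(N,\q_p)$.

With rational coefficients $N$ is a summand of the motive of $(C\times S')^{bn}$. By Kimura's results \cite{kim}, summands of motives of products of curves are finite-dimensional, and a finite-dimensional motive with zero cohomology is zero. Therefore the identity of $N$ is torsion. By Remark \ref{rstand}(1) we can regard $N$ as an integral motive killed by a power of $p$. Its cohomology modulo the other primes then vanishes too. So $N$ is acyclic.

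Finally, $N$ is defined over a finite extension of $F$ inside $K_0$, and we replace it by $\res N$. Over $K$ this motive is the sum of the conjugates of $N$. So it has both required properties.
\end{proof}

\begin{coro}\label{cmain}
1. Singular cohomology is conservative neither on $\chow(\com,\z)$ nor on $\chow(\com,\fp)$.

2. There is a torsion cycle on a smooth projective complex variety whose integral cohomology class is zero, and none of whose exterior powers is algebraically equivalent to zero.

3. There are $p$-primary torsion acyclic Chow motives $N_1,N_2,\dots$ over $\overline\q$ such that no $N_{j+1}$ is a summand of $(N_1\oplus\dots\oplus N_j)\otimes M$ for a Chow motive $M$.
\end{coro}
\begin{proof}
Assertion 1 is immediate.

2. Take the projector $\varepsilon$ that defines $N_\com$. Its class lies in the cohomology of a twist of the acyclic motive $N^\vee\otimes N$. Its exterior powers are non-zero modulo $p$, whereas algebraically trivial cycles over $\com$ are divisible.

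3. We use the motives $N_i=e_mh(Z_i^b)^{\otimes n}$ from the proof of the theorem. Suppose that $N_1,\dots,N_j$ have been chosen, and let $N'$ be their sum. We construct $N=N_{j+1}$ at a place of $\overline\q$ where $Z_1,\dots,Z_j$ have good reduction, taking $K_0$ so large that they have smooth projective models over $\oo_0$.

By Proposition \ref{pkun}(\ref{ik1}), $\Psi(N')$ is the Chow motive obtained by the same formula from the reductions of the $Z_i$. These have the same Betti numbers modulo $p$, and so $H^*(\Psi(N'),\fp)=0$. Hence $\num(\Psi(N')\otimes P)=0$ for all Chow motives $P$ over $k$. It follows that $\hl(N'\otimes N'^\vee\otimes N)=0$.

The evaluation $N'\otimes N'^\vee\otimes Q\to Q$ has a section for $Q=N'\otimes M$, and therefore for any summand $Q$ of such a motive. Since $\hl(N)\ne0$, it has no section for $Q=N$ over $\overline\q$.
\end{proof}

\begin{rema}
1. The weight complex of $N$ is $N$ itself. So $N$ is also killed by the pure functors attached to singular cohomology. In addition, $N$ is numerically trivial over every extension of the base field.

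2. The projection from $\chow(\com,\z)$ to integral homological motives is full, but it kills a non-zero idempotent. So the nilpotence hypothesis of \cite[Proposition 3.2.1]{bkw} fails for integral homological equivalence.

3. Our method needs a degeneration. It gives no information on Chow motives over $\overline{\mathbb F}_\ell$.
\end{rema}

\section{On the conservativity of extension of scalars}\label{sbc}

To show that a motive vanishes over a larger field we need an upper bound for the motive itself, and not just for its cohomology. Such bounds are given in \S\ref{ssize}. In \S\ref{ssb} we construct a family of Severi--Brauer varieties with large limit cohomology. We apply it in \S\ref{sbcmain}.

\subsection{The size of a motive}\label{ssize}

Let $V$ be a free super $R$-module of finite rank, and let $P\in\chow(F,R)$. We say that $V$ {\it dominates} $P$ if, for all $n$, every element of $R[\sg_n]$ that kills $V^{\otimes n}$ also kills $P^{\otimes n}$. We say that $P$ has {\it size at most $s$} if it is dominated by a module of rank at most $s$. In this case $e_{s+1}P^{\otimes n}=0$ by Lemma \ref{lsmith}(2).

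\begin{lem}\label{lsize}
1. If $V$ dominates $P$ and $V'$ dominates $P'$, then $V\oplus V'$ dominates $P\oplus P'$, and $V\otimes V'$ dominates $P\otimes P'$.

2. Each $\lef^q$ has size at most $1$. The motive of an elliptic curve has size at most $4$.
\end{lem}
\begin{proof}
1. Let $A_i(V)$ be the image of $R[\sg_i]$ in the endomorphisms of $V^{\otimes i}$. It is a free $R$-module. Hence $A_i(V)\otimes A_j(V')$ acts faithfully on $V^{\otimes i}\otimes V'^{\otimes j}$. So an element of $R[\sg_i\times\sg_j]$ that kills this module also kills $P^{\otimes i}\otimes P'^{\otimes j}$.

For the tensor product, apply this to the diagonal subgroup of $\sg_n\times\sg_n$. For the sum, expand its $n$th power into $2^n$ summands. After reordering the factors, the matrix entries of an element of $R[\sg_n]$ are given by elements of $R[\sg_i\times\sg_{n-i}]$ that do not depend on the objects.

2. The symmetric groups act trivially on the powers of $\lef^q$. For an elliptic curve $(A,o)$ we have $h(A)=\un\oplus h^1\oplus\lef$, where $h^1$ is given by the symmetric projector $\pi_1=\Delta_A-o\times A-A\times o$. We show that $R^{0|2}$ dominates $h^1$.

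First we check that $\Sigma=\sum_{\sigma\in\sg_3}\sigma$ kills $(h^1)^{\otimes3}$. This is Kimura's argument \cite{kim}, which needs no denominators. The symmetric cube $A^{(3)}$ is a $\pp^2$-bundle over $A$ with relative hyperplane class $\xi=[o+A^{(2)}]$. Its diagonal has codimension $2$ in $A^{(3)}\times_AA^{(3)}$. Since $\ch^2(A)=0$, the projective bundle theorem puts the class of the diagonal into the ideal generated by $\xi\times1$ and $1\times\xi$.

Now pull back to $A^3\times A^3$. The diagonal becomes $\Sigma$, and $\xi$ becomes $\sum pr_i^*[o]$. So $\Sigma$ is a sum of exterior products in which one of the six factors is $[o]$. As $\pi_1$ kills $[o]$, we get $\pi_1^{\otimes3}\circ\Sigma\circ\pi_1^{\otimes3}=0$.

It remains to show that the surjection $R[\sg_n]/(\Sigma)\to A_n(R^{0|2})$ is bijective. Modulo $\Sigma$, a permutation with a decreasing subsequence of length $3$ is a combination of lexicographically smaller ones. So the source is spanned by the permutations without such subsequences. By the Robinson--Schensted correspondence, their number is the sum of the squared dimensions of the irreducible representations of $\sg_n$ whose diagrams have at most two rows. By Schur--Weyl duality this is the rank of the target.
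\end{proof}

\subsection{A degenerating family of Severi--Brauer varieties}\label{ssb}

Assume that $\zeta\in K_0$, and take $K=K_0(\pi^{1/p^\infty})$; so $k=k_0$ is finite. Let $E/K_0$ be the unramified extension of degree $p$, with valuation ring $\oo_E$ and residue field $k_E$. We identify its Galois group $G$ with $\z/p$.

We start with a toric degeneration of $\pp^{p-1}$ (a Mustafin variety). Let $u_i$, $i\in\z/p$, be a basis of a lattice, and put $w_i=u_{i+1}-u_i$. For disjoint subsets $J,J'\subset\z/p$ with $J'\ne\z/p$, let $\sigma(J,J')$ be the cone spanned by the $u_j$, $j\in J$, and the $w_j$, $j\in J'$. Let $\kappa$ be the character that has the value $1$ on each $u_i$. Put $c=2^p-1-p$.

\begin{lem}\label{ltoric}
1. The cones $\sigma(J,J')$ form the fan of a smooth toric scheme $W$. The morphism $\kappa:W\to\af^1$ is obtained from $\af^1\times\pp^{p-1}\to\af^1$ by successively blowing up smooth projective toric centres of codimension $2$ that lie over $0$. Over a field, the Chow groups of these centres have total rank $c$.

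2. Over a field, the Chow groups of $\kappa^{-1}(0)$ are generated by the orbit closures $W_J$ that correspond to the cones $\sigma(J,\emptyset)$, $J\ne\emptyset$.
\end{lem}
\begin{proof}
1. The fan of $\af^1\times\pp^{p-1}$ has the rays $u_1,w_1,\dots,w_p$. For $j=1,\dots,p-1$ we subdivide the cone $\langle u_j,w_j\rangle$ by the ray $u_{j+1}=u_j+w_j$. By induction, after $j$ steps the minimal sets of rays that do not span a cone are
$$\{u_i,w_i\}\ \ (i\le j),\qquad\{w_1,\dots,w_p\},\qquad\{u_{j+1},w_{j+1},\dots,w_p\}.$$
For $j=p-1$ this is our fan. Each step increases the number of maximal cones by the rank of the Chow group of the centre. Altogether this number grows from $p$ to $2^p-1$.

2. These groups are generated by the orbit closures $W_{J,J'}$ with $J\ne\emptyset$. We use induction on $|J'|$. The vectors $u_j$ ($j\in J$) and $w_j$ ($j\notin J$) form a basis. For $i\in J'$ take the character dual to $w_i$ in this basis. Its divisor on $W_{J,J'\setminus\{i\}}$ is the sum of $W_{J,J'}$ and of multiples of the $W_{J\cup\{j\},J'\setminus\{i\}}$.
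\end{proof}

The cocharacter $\sum u_i$ gives an action of $\gm$ on $W$ for which $\kappa$ has weight $p$. The group $G$ acts on $W$ by shifting indices; it commutes with $\gm$ and preserves $\kappa$. Let $W'=W_{\oo_E}/G$ be the corresponding twisted form over $\oo_0$. Its open torus is the Weil restriction of $\gm$ from $\oo_E$, and $\kappa$ is the norm on this torus.

Return to the curve $\cp_r$ of \S\ref{ssurf}, and write $z_i=t_i/s_i$. Let $\hat\cp\to\cp_r$ be the $\gm$-torsor on which the sections of $\oo(1,\dots,1)$ are the functions of weight $1$. The function $\varphi=\prod_i(s_i^p-t_i^p)$ has weight $p$ and defines the divisor $D$. We put
$$\cx=\{(w,y)\in W'\times\hat\cp:\ \kappa(w)=\varphi(y)\}/\gm,$$
and denote its generic fibre by $X$. The action $t_i\mapsto\zeta t_i$ preserves $\varphi$, and so $\Gamma$ acts on $\cx$.

Locally on $\cp_r$, the scheme $\cx$ is the pull-back of $W'\to\af^1$ along a local equation of $D$. This equation is an \'etale map near $D$. Outside $D$ the fibres of $\cx\to\cp_r$ are Severi--Brauer varieties of dimension $p-1$. Lemma \ref{ltoric}(1) gives the following description.
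\begin{quote}
$(*)$ Over $\oo_E$, the scheme $\cx$ is obtained from the projectivization of a $\Gamma$-equivariant vector bundle of rank $p$ on $\cp_r$ by $\Gamma$-equivariant blow-ups. The centres are the products of $D$ with the centres in Lemma \ref{ltoric}(1).
\end{quote}
Thus $\cx$ is projective, and it is an elementary model of $X$. Moreover, $h(X_E)$ is a sum of twists of $\un$.

\begin{pr}\label{psb}
1. $\dim\hl(X)^\Gamma\ge2(p-1)(r-1)$.

2. Put $V=\ch^*(X_E)/p$ and $\Delta=G\times\Gamma\times\Gamma$, where $G$ acts on $V\otimes V$ diagonally. Then $V\otimes V$ contains a free $\fp[\Delta]$-submodule with a homogeneous basis, whose rank $f$ satisfies
$$pf\ge r^2(c^2-(p-1)^2).$$
\end{pr}
\begin{proof}
1. Each $X_\nu$ is isomorphic to $\pp^{p-1}_k$, since $k$ is finite. The generic fibre $\Xi$ of $X_v\to\pp^1_k$ has a dense open subset given by the equation
$$N_{k_E(z)/k(z)}(u)=\pm(1-z^p).$$
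The right hand side has a simple zero at $z=1$, and so it is not a norm. Thus $\Xi$ is the Severi--Brauer variety of a division algebra of degree $p$.

It follows that every subvariety of $\Xi$ of positive codimension has degree divisible by $p$ over a splitting field. Indeed, by \cite[\S8, Theorem 4.1]{qui}, the image of the Grothendieck group of $\Xi$ in that of $\pp^{p-1}$ is spanned by $[\oo]$ and the $p[\oo(-i)]$, $0<i<p$. So its elements of rank zero are divisible by $p$.

The degree of the restriction of a cycle to a smooth fibre of $X_v\to\pp^1_k$ does not depend on the fibre. Hence $\partial^q=0$ for $1\le q\le p-1$. By Proposition \ref{plim}(\ref{il4}), for these $q$ we have $\hl^{1,q}(X)=\fp^{r-1}$, with trivial action of $\Gamma$. The dual spaces $\hl^{-1,p-q}(X)$ give the other half of the estimate.

2. Let $V_0\subset V$ be the image of the Chow groups of the fibre over $x=0$. For $d\in D(K_0)$ let $V_d$ be the image in $V/V_0$ of the Chow groups of the fibre over $d$. These spaces are $G$-stable. The group $\Gamma$ preserves $V_0$ and permutes the $V_d$ freely, with $r$ orbits.

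All fibres of a projective bundle over $\pp^1$ support the same classes. Hence $(*)$ and the blow-up formula identify $V_d$ with the contribution to $V$ of the centres that lie over $d$. So $\dim V_d=c$, and the sum of the $V_d$ is direct.

The class of a point lies in $V_0$. So by Lemma \ref{ltoric}(2), $V_d$ is generated by the classes $W_J$ with $\emptyset\ne J\ne\z/p$. The group $G$ permutes these subsets freely. Thus $V_d$ is the quotient of a free $\fp[G]$-module of dimension $2^p-2$ by a submodule $I_d$ of dimension $p-1$.

In the stable category of $\fp[G]$-modules the syzygy functor $\Omega$ has period $2$. Therefore in this category
$$V_d\otimes V_{d'}\cong\Omega^{-2}(I_d\otimes I_{d'})\cong I_d\otimes I_{d'}.$$
So $V_d\otimes V_{d'}$ has a $G$-free summand of dimension at least $c^2-(p-1)^2$. The group $\Gamma\times\Gamma$ permutes the pairs $(d,d')$ freely, with $r^2$ orbits. Hence $V\otimes V$ has a $\Delta$-free subquotient of the required rank. Free modules are both projective and injective, and so this subquotient is a direct summand. The Krull--Schmidt theorem, applied to the graded pieces, gives a homogeneous basis.
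\end{proof}

\subsection{Motives killed by a finite extension}\label{sbcmain}

\begin{theo}\label{tbc}
1. Let $K_0$ be a henselian discretely valued field with finite residue field of characteristic $\ne p$, and let $E/K_0$ be unramified of degree $p$. Then there is a non-zero $N\in\chow(K_0,\z)$, killed by $p$, such that $N_E=0$.

2. Let $L/F$ be an extension of number fields with $L\ne F$. Then there is a non-zero $N\in\chow(F,\z)$ such that $N_L=0$. If $L/F$ is Galois, then $N$ can be chosen to be killed by any given prime divisor of $[L:F]$.
\end{theo}
\begin{proof}
1. The extension $K_0(\zeta)/K_0$ is unramified of degree prime to $p$. So by Remark \ref{rstand}(2) we may assume that $\zeta\in K_0$. Let $Z=T(X)$, where $X$ is as in \S\ref{ssb} and $r$ is large.

{\it Step 1: we split off motives of $E$-schemes.} We work with relative Chow motives over $S^2=S\times S$, with coefficients in $R$. Let $M$ be the motive of $Z^2$. Let $Q$ be the motive of the Galois covering $S'^2_E\to S^2$, whose group is $\Delta$. The pull-back of $Z^2$ to this covering is $X_E^2\times_ES'^2_E$, with the diagonal action of $\Delta$.

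Hence a class $x\in\ch^q(X_E^2)$ defines a morphism $Q\otimes\lef^q\to M$, and a class $y$ of dimension $q'$ defines a morphism $M\to Q\otimes\lef^{q'}$. Their composition is zero if $q\ne q'$. If $q=q'$, it is the element of $\operatorname{End}(Q)=R[\Delta]$ whose coefficients are the intersection numbers $\langle\delta x,y\rangle$, $\delta\in\Delta$, computed over $E$.

Let $x_1,\dots,x_f$ lift the basis given by Proposition \ref{psb}(2). The intersection pairing on $V\otimes V=\ch^*(X_E^2)/p$ is perfect. So there are homogeneous classes $y_1,\dots,y_f$ such that, modulo $p$, $\langle\delta x_i,y_j\rangle$ is $1$ if $i=j$ and $\delta=1$, and is $0$ otherwise. The composition
$$\bigoplus_{i=1}^fQ\otimes\lef^{q_i}\to M\to\bigoplus_{i=1}^fQ\otimes\lef^{q_i}$$
is then a matrix over $R[\Delta]$ that is congruent to the identity modulo $p$. So it is invertible, and $M\cong M'\oplus\bigoplus_iQ\otimes\lef^{q_i}$. Let $P\in\chow(K_0,R)$ be the absolute motive underlying $M'$. It is a summand of $h(Z^2)$, and hence it is admissible.

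{\it Step 2: an upper bound over $E$.} By $(*)$, the motive of $Z_E$ over $S_E$ is the sum of $2p$ twists of the unit and of $cr$ twists of the motive of $S'_E$. So $M_E$ is a sum of $(2p+cr)^2$ twists of motives of Galois coverings of $S_E^2$. Each of these coverings is a product of two elliptic curves. The endomorphism ring of each summand is the group ring of a $p$-group over $R$, and so it is local.

Now $Q_E$ is a sum of $p$ such objects. By the Krull--Schmidt theorem, $M'_E$ is a sum of $(2p+cr)^2-pf$ of them. Lemma \ref{lsize} and Proposition \ref{psb}(2) show that $P_E$ has size at most
$$s=16\bigl((p-1)^2r^2+4pcr+4p^2\bigr).$$

{\it Step 3: a lower bound over $K_0$.} The complement of $P$ in $h(Z^2)$ is a sum of twists of $h(S'^2)\otimes h(\spe E)$, and $\Psi(h(\spe E))=h(\spe k_E)$. All intersection numbers on a $k_E$-scheme, computed over $k$, are divisible by $p$. So this complement has zero limit cohomology, and $\hl(P)=\hl(Z^2)$.

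By Propositions \ref{ptorus} and \ref{psb}(1), the even and the odd part of $\hl(Z)$ have dimension at least $4(p-1)(r-1)$. Hence the even part of $\hl(P)$ has dimension at least
$$32(p-1)^2(r-1)^2.$$

For large $r$ this number exceeds $s$. Put $N=e_{s+1}P^{\otimes n}$. Then $N_E=0$ by Step 2, whereas $\hl(N)\ne0$ by Lemma \ref{lsmith}(1) and Proposition \ref{plim}(\ref{il2}). The norm argument shows that $N$ is killed by $p$. So $N$ is integral by Remark \ref{rstand}(1).

2. The Galois group of the normal closure of $L/F$ acts transitively on the set of $F$-embeddings of $L$. By a theorem of Fein, Kantor and Schacher \cite{fks}, a finite transitive permutation group of degree greater than $1$ contains an element $g$ of prime power order without fixed points. Let $p$ be this prime. If $L/F$ is Galois, we can take for $g$ any element of prime order.

By Chebotarev's theorem, $g$ is a Frobenius element at some unramified place of $F$ that does not divide $p$. Let $K_0$ be the henselization of $F$ at this place. Then $L\otimes_FK_0$ is a product of unramified extensions of $K_0$, whose degrees are the lengths of the orbits of $g$. These lengths are divisible by $p$. So the motive $N$ of assertion 1 vanishes over each factor.

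Chow groups commute with filtered unions of fields. Hence $N$ is defined over a finite extension $F'\subset K_0$ of $F$ such that it vanishes over all factors of $L\otimes_FF'$. Then $\res N$ is the required motive by Remark \ref{rstand}(2).
\end{proof}

\begin{rema}
By Remark \ref{rstand}(3), for every $L/F$ as above the Rost nilpotence principle fails for some $F$-rational variety. In contrast, its analogue for \'etale motivic cohomology holds for all smooth projective schemes over $F$ \cite{rs}. Our examples involve elliptic curves, and we do not know whether the principle holds for geometrically cellular varieties.
\end{rema}

\end{document}
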